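\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Fl}{\mathbb{F}_{\ell}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathbb{X}_F}
\newcommand{\Vo}{\mathscr{V}_0}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfd}{\mathfrak{d}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Selmer groups of twists of polynomial height]{The $\ell^{\infty}$-Selmer groups of twists whose height is polynomial in the conductor}
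\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smith has shown that half of the quadratic twists of a fixed rational elliptic curve have $2^{\infty}$-Selmer corank $0$ and half have corank $1$. For curves without rational $2$-torsion, we prove this uniformly in the curve: both proportions are within $\epsilon$ of $1/2$ once the height bound exceeds a power of the conductor that depends only on $\epsilon$. We prove a similar theorem for degree $\ell$ twists of abelian varieties over number fields, under mild conditions on the $\ell$-torsion. The proof needs no distributional information about the fixed point Selmer groups, which may be as large as a power of the conductor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Smi1,Smi2}, Smith determined the distribution of $\ell^{\infty}$-Selmer groups in many degree $\ell$ twist families. With the later paper \cite{Smi3}, this shows that the $2^{\infty}$-Selmer corank is $0$ for half of the quadratic twists of any elliptic curve over $\QQ$ and is $1$ for the other half. In these results the curve is fixed, and the height of the twists tends to infinity.

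Our goal is to show that this behavior sets in when the height is a power of the conductor. The relation to the earlier results is like the relation of Linnik's theorem to Dirichlet's.

\begin{thm}\label{thm:goldfeld}
For every $\epsilon>0$, there is $C>0$ with the following property. Take $A/\QQ$ to be any elliptic curve with no rational point of order $2$, take $N$ to be its conductor, and take $H\ge N^C$. Then, for $r=0$ and for $r=1$,
\[
\left|\frac{\#\{d \text{ squarefree}:\ |d|\le H,\ \operatorname{corank}\Sel_{2^{\infty}}A^d=r\}}{\#\{d \text{ squarefree}:\ |d|\le H\}}-\frac12\right|\le\epsilon .
\]
\end{thm}

According to the preprint \cite{OAI1}, a rational elliptic curve whose $2^{\infty}$-Selmer corank is $0$ or $1$ has this same analytic rank and Mordell--Weil rank. With that result, Theorem \ref{thm:goldfeld} gives the density form of Goldfeld's conjecture uniformly in the curve. For comparison, Hoffstein and Kontorovich \cite{HK} find a single twist of polynomial size with nonzero central value.

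The method also applies in odd degree, over number fields, and in higher dimension. Given an abelian variety $A$ over a number field, we take $Q_A$ to be twice the product of the norms of its primes of bad reduction.

\begin{thm}\label{thm:odd}
Choose a number field $F$, an odd prime $\ell$, an integer $g\ge1$, and $\epsilon>0$. Then there is $C>0$ with the following property. Take $A/F$ to be any abelian variety of dimension $g$ such that $A[\ell]$ is absolutely irreducible and some element of $G_{F(\mu_\ell)}$ fixes no nonzero point of $A[\ell]$. If $H\ge Q_A^C$, then
\[
\rank(A/L)=\rank(A/F)
\]
for all but a proportion $\epsilon$ of the cyclic degree $\ell$ extensions $L/F$ of absolute discriminant at most $H$.
\end{thm}

For a fixed $A$, this conclusion is predicted in \cite[Section 3.3]{Smi2}, following the conjectures of \cite{DFK}. The obstacle identified there is the diagonal of the symmetric Cassels--Tate pairings. Our argument treats diagonal and off-diagonal entries in the same way.

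These theorems do not follow from keeping track of the constants in \cite{Smi1,Smi2}. That work begins by bounding the moments of the fixed point Selmer group, which for quadratic twists is the $2$-Selmer group. No such bound is available in our range. For the curves of Theorem \ref{thm:goldfeld}, the known bounds on $\#\Sel_2A$ are powers of $N$; see \cite{BSTTTZ}. So we must allow the $2$-Selmer rank to have order $\log N$, while a typical $d\le N^C$ has only about $\log\log N$ prime factors with which to lower it. Furthermore, nearly all of these prime factors are too small for the Chebotarev density theorem to apply in $\QQ(A[2])$.

Our results have the following limits. The exponent $C$ depends on $\epsilon$, we do not treat reducible $A[\ell]$, and we find the typical corank without finding the full distribution of the Selmer groups. The uniformity also uses the recent exclusion of Landau--Siegel zeros \cite{OAI2,Guo}. This enters only in Proposition \ref{prop:silent}, and it is not needed for a fixed $A$.

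\subsection{Our method}
From \cite{Smi1} we take the plan of arranging twists in grids and showing that an alternating sum over a cube in a grid is governed by a Frobenius element. We vary only a bounded number of primes, each of size a small power of $H$. These primes are \emph{silent} in the sense of Mazur and Rubin \cite{MR18}, meaning that $A[\ell]$ has no local cohomology at them. Such primes also underlie the horizontal $p$-adic $L$-functions of \cite{KN}. As in \cite{MR05,Nek}, all the Selmer groups on the grid are then kernels of specializations of one square matrix $M$ over a group ring.

We count the elements of these kernels using additive characters. There are as many terms as a power of the conductor, so we need to save a power of $H$ in each. The Cauchy--Schwarz inequality replaces $M$ by one of its higher differences. We show that this difference is a Bockstein pairing, and that it is given by the character of a monomial Artin representation of Heisenberg type. For the first Cassels--Tate pairing, governing fields of this type appear in \cite{Smi0,Mor}. Changing a prime in the cube gives an orthogonal representation, so a large sieve provides the power saving. Here we use H\"older's inequality in the manner of \cite{LOS}.

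As a result, the average number of Selmer elements grows too slowly from one level to the next to allow an excess corank for many twists. The passage from the first level to the second needs a separate argument, since there is no cube to vary. For this step we use a large sieve that loses no logarithm.

\subsection{An overview of this paper}
Section \ref{sec:results} states the main theorem and a variant for short intervals and arithmetic progressions. Section \ref{sec:examples} deduces the two theorems above. We construct the matrix $M$ in Section \ref{sec:matrix} and compute its differences in Section \ref{sec:heis}. Section \ref{sec:sieve} proves the large sieve, which is applied to grids in Section \ref{sec:grids}. In Section \ref{sec:gridding}, we cover natural families of twists by grids and finish the proofs.

\section{Main results}\label{sec:results}

\begin{notat}\label{notat:basic}
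Fix a number field $F$, a prime $\ell$, and an integer $g\ge1$. All implied constants may depend on these data. They never depend on the abelian variety. Take $F_1=F(\mu_\ell)$. We write $\mu_\ell$ additively, we write $|\mfn|$ for the norm of an ideal $\mfn$, and we take $e(a)=\exp(2\pi i a/\ell)$ for $a\in\Fl$.

Fix a finite set $\Vo$ of places of $F$ that contains the archimedean places and the places over $\ell$. We take it large enough that
\begin{enumerate}
\item the ring of $\Vo$-integers is a principal ideal domain, and
\item an element of $F^{\times}$ is an $\ell^{th}$ power if it is one at each place of $\Vo$ and all its valuations are divisible by $\ell$.
\end{enumerate}
A \emph{twist} is a continuous homomorphism $\chi\colon G_F\to\Fl$. Its height is the product of the norms of the primes outside $\Vo$ where it ramifies. Take $\XX(H)$ to be the set of twists of height at most $H$.

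Take $\OO=\Z_\ell[\xi]$, where $\xi$ is a primitive $\ell^{th}$ root of unity, and take $\omega=\xi-1$. Given an abelian variety $A/F$ of dimension $g$, take $A^\chi$ to be the twist of $A\otimes\Z[\xi]$ by $\xi^{\chi}$, as in \cite[Section 3.3]{Smi2}. Write $\Sel A^\chi$ for its $\ell^\infty$-Selmer group, and define
\[
r_{\omega^j}(A^\chi)=\dim_{\Fl}\ (\Sel A^\chi)[\omega^j]\big/(\Sel A^\chi)[\omega^{j-1}].
\]
This sequence is nonincreasing in $j$, and its limit is the $\OO$-corank of $\Sel A^\chi$. If $\chi\neq0$ cuts out the field $L$, then, for every $j$,
\begin{equation}\label{eq:growth}
\rank(A/L)-\rank(A/F)=\rank(A^\chi/F)\le(\ell-1)\cdot r_{\omega^j}(A^\chi).
\end{equation}
\end{notat}

\begin{ass}\label{ass:main}
The $\Fl[G_F]$-module $V=A[\ell]$ is irreducible, and some element of $G_{F_1}$ fixes no nonzero element of $V$.
\end{ass}

\begin{defn}
Suppose Assumption \ref{ass:main} holds. A polarization gives an alternating pairing on $T_\ell A$. Dividing it by the largest possible power of $\ell$ and reducing gives an equivariant alternating pairing $\langle\ ,\ \rangle\colon V\times V\to\mu_\ell$. This is perfect since $V$ is irreducible, and we use it to identify $V$ with $V^\vee=\Hom(V,\mu_\ell)$.

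Take $\EE$ to be the finite field $\operatorname{End}_{G_F}V$, take $\alpha\mapsto\alpha^*$ to be the adjoint involution on $\EE$, and define
\[
\rho(A)=\begin{cases}\dim_{\mathbb{F}_2}\{\alpha\in\EE:\alpha^*=\alpha\}&\text{if }\ell=2,\\
\left\lfloor\tfrac12\dim_{\Fl}\EE\right\rfloor&\text{if }\ell>2.\end{cases}
\]
If $V$ is absolutely irreducible, then $\rho(A)$ is $1$ for $\ell=2$ and is $0$ for $\ell>2$.
\end{defn}

\begin{thm}\label{thm:main}
Given $F$, $\ell$, $g$, and $\epsilon>0$, there are $k,C>0$ so that, for every $g$-dimensional abelian variety $A/F$ satisfying Assumption \ref{ass:main} and every $H\ge Q_A^C$, we have
\[
\#\{\chi\in\XX(H):\ r_{\omega^{k+1}}(A^\chi)>\rho(A)\}\le\epsilon\cdot\#\XX(H).
\]
\end{thm}

The power saving behind this theorem can be spent on thinning the family of twists instead.

\begin{thm}\label{thm:short}
Take $F=\QQ$ and $\ell=2$. Given $g$ and $\epsilon>0$, there are $k,C,\delta>0$ with the following property. Suppose that $A$ has dimension $g$ and satisfies Assumption \ref{ass:main}, that $H\ge C$, and that $\log Q_A\le(\log H)^{1/3}$. Choose coprime integers $a,q$ with $1\le q\le H^\delta$. Then $r_{2^{k+1}}(A^d)\le\rho(A)$ for all but a proportion $\epsilon$ of the integers $d\equiv a \bmod q$ in $(H,H+H^{1-\delta}]$.
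\end{thm}

The closest earlier work we know is \cite{Bor}, which finds the average size of the $2$-Selmer group of the congruent number curves in progressions whose modulus is a power of $\log H$.

\section{Examples and non-examples}\label{sec:examples}

By \eqref{eq:count} below, changing the height by a bounded factor changes the number of twists by a bounded factor. So Theorem \ref{thm:main} also holds if we order quadratic twists by $|d|$, or cyclic extensions by discriminant.

\begin{proof}[Proof of Theorem \ref{thm:goldfeld}]
The image of $G_\QQ$ in $\mathrm{GL}_2(\mathbb{F}_2)$ contains an element of order $3$, so Assumption \ref{ass:main} holds. The field $\EE$ is $\mathbb{F}_2$ or $\mathbb{F}_4$, and $\alpha^*=\operatorname{tr}\alpha-\alpha$. In both cases $\rho(A)=1$, so Theorem \ref{thm:main} bounds the corank by $1$ outside an arbitrarily small proportion of twists.

The parity of the corank is given by the root number \cite{Mon}, so it remains to show that root numbers equidistribute. Write $d=d_0\cdot(-1)^{(m-1)/2}m$, where $m$ is positive and prime to $2N$ and $d_0$ divides $2N$. If $A^{d_0}$ has conductor $N_0$, then the root number of $A^d$ is that of $A^{d_0}$ times the Jacobi symbol $\left(\frac{-N_0}{m}\right)$. This is a nonprincipal character of $m$ with modulus $N^{O(1)}$. Its sum over the squarefree $m\le H/|d_0|$ prime to $2N$ is therefore $O(N^{O(1)}H^{1/2})$. Summing over $d_0$ gives the theorem.
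\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
Here $\rho(A)=0$, so the result follows from Theorem \ref{thm:main} and \eqref{eq:growth}.
\end{proof}

\begin{ex}
Theorem \ref{thm:odd} applies to every elliptic curve over $\QQ$ with no rational $\ell$-isogeny. Indeed, complex conjugation shows that $V$ is absolutely irreducible. If every element of $G_{\QQ(\mu_\ell)}$ had a nonzero fixed vector, the image of this group would be a normal $\ell$-subgroup of the image of $G_\QQ$, and hence trivial. The image of $G_\QQ$ would then be abelian, which is impossible.
\end{ex}

\begin{ex}
Take $\ell=2$, and suppose $G_F$ acts on $A[2]$ through the full symplectic group. Then Assumption \ref{ass:main} holds and $\rho(A)=1$. Such a variety may have universal $2$-Selmer elements, which are excluded in \cite[Section 3.2]{Smi2}. They cost us only a bounded factor.
\end{ex}

\begin{ex}
If $A$ has a rational point of order $\ell$, it has no silent primes, and our method says nothing.
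\end{ex}

\section{The Selmer matrix of a grid}\label{sec:matrix}

From now on, $A$ satisfies Assumption \ref{ass:main}, and $K=F_1(V)$. The field $K$ has bounded degree, and its discriminant and class number are at most $Q_A^{O(1)}$.

\begin{defn}
For each prime $\mfp\notin\Vo$ that splits completely in $F_1$, fix a decomposition group $G_\mfp\subseteq G_{F_1}$ and a Frobenius element $\sigma_\mfp$ in it. A \emph{marked prime} is a pair $p=(\mfp,\iota)$, where $\iota\colon\mu_\ell\to\Fl$ is an isomorphism. We take $|p|=|\mfp|$.

Identify $\frac1\ell\Z/\Z$ with $\Fl$. By Notation \ref{notat:basic}(2) and Poitou--Tate duality, we may fix a twist $\chi_p$, unramified outside $\Vo\cup\{\mfp\}$, so that
\begin{equation}\label{eq:marked}
\inv_\mfp(\chi_p\cup\kappa)=\iota(\kappa(\sigma_\mfp))\quad\text{for all unramified }\kappa\in H^1(G_\mfp,\mu_\ell).
\end{equation}
Every twist is uniquely the sum of a twist unramified outside $\Vo$ and some $\chi_p$ with distinct underlying primes. We say that these $p$ \emph{occur} in the twist.

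We call $p$ and $\mfp$ \emph{silent} if $A$ has good reduction at $\mfp$ and $\sigma_\mfp$ fixes no nonzero element of $V$.
\end{defn}

If $\mfp$ is silent, local duality and the Euler characteristic formula give $H^i(G_\mfp,V)=0$ for all $i$. The same then holds for any module with a finite filtration whose quotients are isomorphic to $V$.

\begin{defn}
Choose a twist $\chi_0$. Take $\Sigma$ to consist of $\Vo$, the bad primes of $A$, and the primes where $\chi_0$ ramifies. A \emph{grid} with base $\chi_0$ is a product $X=X_1\times\dots\times X_k$ of finite sets of silent marked primes outside $\Sigma$, with no prime of $F$ underlying elements of two different $X_i$. For $x=(p_1,\dots,p_k)$ in $X$, we take
\[
\chi(x)=\chi_0+\chi_{p_1}+\dots+\chi_{p_k}.
\]
We call the grid \emph{pure} if, for each $i$, the marking $\iota$ and the restrictions $\chi_p|_{G_v}$ for $v\in\Sigma$ do not depend on $p\in X_i$. Finally, we take
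\[
s=\#\Sigma+\log Q_A .
\]
\end{defn}

A grid can be partitioned into $e^{O(ks)}$ pure grids. Write $G_{\Sigma}$ for the Galois group of the maximal extension of $F$ unramified outside $\Sigma$. Restricting to $K$ and applying class field theory gives
\begin{equation}\label{eq:trivial}
\dim H^1(G_\Sigma,V)\ll s.
\end{equation}
This is the only bound on fixed point Selmer groups that we will use.

\begin{notat}
Take $X$ to be a nonempty pure grid, fix $x^*=(p_i^*)_i$ in $X$, and take $T=T_\ell A^{\chi(x^*)}$. Take $P$ to be the set of primes underlying the $X_i$, and take $G=G_{\Sigma\cup P}$. Take $\Delta$ to be the quotient of $G$ cut out by the characters $\chi_p-\chi_{p'}$ with $p,p'$ in the same $X_i$. By purity, $G_v$ has trivial image in $\Delta$ for $v\in\Sigma$. The ring
\[
R=(\OO/\omega^{k+1})[\Delta]
\]
is local and Artinian, with residue field $\Fl$. Each $x\in X$ gives a homomorphism $\theta\mapsto\theta(x)$ from $R$ to $\OO/\omega^{k+1}$ through the character $\xi^{\chi(x)-\chi(x^*)}$ of $\Delta$.

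For $v\in\Sigma$, take $L_v\subseteq H^1(G_v,T)$ to be the image of the $\ell$-adic completion of $A^{\chi(x^*)}(F_v)$. Given a finite $R$-module $B$, take $W_B=T\otimes_\OO B$ with the diagonal action of $G$. Take $\mathscr{S}(B)$ to be the group of classes in $H^1(G,W_B)$ whose restriction to each $v\in\Sigma$ lies in the image of $L_v\otimes B$. Take $\mathscr{S}^\vee(B)$ to be the group of classes in $H^1(G,W_B^\vee)$ that annihilate these images, where $W_B^\vee$ is the Cartier dual.
\end{notat}

\begin{prop}\label{prop:matrix}
There is an integer $r\ll s$ and an $r\times r$ matrix $M$ with entries in the maximal ideal of $R$ so that, naturally in $B$,
\[
\ker(M\colon B^r\to B^r)\cong\mathscr{S}(B),\qquad \operatorname{coker}(M\colon B^r\to B^r)\cong\Hom(\mathscr{S}^\vee(B),\QQ/\Z).
\]
For $x\in X$ and $j\le k+1$, the kernel of $M(x)$ on $(\OO/\omega^j)^r$ is isomorphic to $(\Sel A^{\chi(x)})[\omega^j]$.
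\end{prop}

\begin{proof}
Take $\mathscr{Z}_v\subseteq C^1(G_v,T)$ to be the module of cocycles with class in $L_v$. The quotient $H^1(G_v,T)/L_v$ is the Tate module of $H^1(G_v,A^{\chi(x^*)})$, so it is torsion-free. Hence $C^1(G_v,T)/\mathscr{Z}_v$ is torsion-free.

Define a complex $\mathscr{C}(B)$ by taking $\mathscr{C}^i(B)=C^i(G,W_B)$ for $i\le1$ and
\begin{align*}
\mathscr{C}^2(B)&=C^2(G,W_B)\oplus\bigoplus_{v\in\Sigma}C^1(G_v,W_B)/(\mathscr{Z}_v\otimes B),\\
\mathscr{C}^i(B)&=C^i(G,W_B)\oplus\bigoplus_{v\in\Sigma}C^{i-1}(G_v,W_B)\qquad\text{for }i\ge3,
\end{align*}
with differential $(z,(z_v)_v)\mapsto(dz,(z|_{G_v}-dz_v)_v)$. The terms of $\mathscr{C}(R)$ are flat over $R$, hence free, and $\mathscr{C}(B)=\mathscr{C}(R)\otimes_RB$.

The first cohomology group of $\mathscr{C}(B)$ is $\mathscr{S}(B)$. The primes of $P$ have no local cohomology and $V^{G}=0$, so the Poitou--Tate theorem \cite[Theorem I.4.10]{Mil} shows that the cohomology vanishes outside degrees $1$ and $2$. It also shows that the second cohomology group is dual to $\mathscr{S}^\vee(B)$. The pairing is given by the usual formula
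\begin{equation}\label{eq:PT}
\big((z,(z_v)_v),\,\Psi\big)\longmapsto\sum_{v\text{ of }F}\inv_v\big(z_v\cup\Psi-\eta|_{G_v}\big).
\end{equation}
Here $\eta\in C^2(G_F,\overline{F}^\times)$ satisfies $d\eta=z\cup\Psi$. For $v\notin\Sigma$, the cochain $z_v$ is any solution to $dz_v=z|_{G_v}$, taken to be unramified if $v\notin P$. This formula extends both the local Tate pairings and the Poitou--Tate pairing on everywhere locally trivial classes, so it is perfect by the five lemma.

A bounded below complex of free modules over a local Artinian ring is the sum of a contractible complex and a complex of free modules whose differentials vanish modulo the maximal ideal. In our case, the latter is concentrated in degrees $1$ and $2$, with ranks $\dim\mathscr{S}(\Fl)$ and $\dim\mathscr{S}^\vee(\Fl)$. By Wiles's formula \cite[Theorem 8.7.9]{NSW}, the difference between these ranks is
\[
\sum_{v\in\Sigma}\big(\dim L_v/\omega L_v-\dim V^{G_v}\big)=\sum_{v\in\Sigma}\big(\rank_\OO L_v-\rank_\OO T^{G_v}\big)=g[F:\QQ]-g[F:\QQ]=0.
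\]
The first equality holds because $L_v$ contains the torsion of $H^1(G_v,T)$. This gives the square matrix $M$. Classes in $\mathscr{S}(\Fl)$ are trivial at the primes of $P$, so $r\ll s$ by \eqref{eq:trivial}.

Finally, take $B=\OO/\omega^j$, with $R$ acting through $x$. Then $W_B\cong A^{\chi(x)}[\omega^j]$. The twists $\chi(x)$ and $\chi(x^*)$ agree locally on $\Sigma$, so $\mathscr{S}(B)$ is the $\omega^j$-Selmer group of $A^{\chi(x)}$. This equals $(\Sel A^{\chi(x)})[\omega^j]$ since $V^G=0$.
\end{proof}

Taking $B=\Fl$, we attach a class $\phi_u\in\mathscr{S}(\Fl)$ to each $u\in\Fl^r$. We attach a class $\psi_w\in\mathscr{S}^\vee(\Fl)$ to each $w\in\Fl^r$ by viewing $w^{\top}$ as a functional on the cokernel. Both maps are injections into $H^1(G_\Sigma,V)$.

\begin{defn}
Given characters $a_1,\dots,a_j\colon\Delta\to\Fl$, take $\partial(a_1,\dots,a_j)\colon R\to\Fl$ to be the $\OO$-linear map sending $\sigma\in\Delta$ to $\prod_ia_i(\sigma)$. It is multilinear in the $a_i$. For $I\subseteq\{1,\dots,j\}$, we write $\partial(a_I)$ for the map attached to $(a_i)_{i\in I}$.
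\end{defn}

This map has two interpretations. First, choose $p_i^0,p_i^1\in X_i$ for $i\le j$, fix the other coordinates, and take $a_i=\chi_{p_i^1}-\chi_{p_i^0}$. This defines a \emph{cube} in $X$ with vertices $x^{\mathbf{n}}$ for $\mathbf{n}\in\{0,1\}^j$. Since $\xi^a-1\equiv a\omega \bmod\omega^2$, we have
\begin{equation}\label{eq:difference}
\sum_{\mathbf{n}}(-1)^{j-n_1-\dots-n_j}\,\theta(x^{\mathbf{n}})\equiv\omega^j\cdot\partial(a_1,\dots,a_j)\theta\ \bmod\omega^{j+1}\quad\text{for all }\theta\in R.
\end{equation}
Second, make $\Fl[\varepsilon_1,\dots,\varepsilon_j]/(\varepsilon_1^2,\dots,\varepsilon_j^2)$ into an $R$-algebra by $\sigma\mapsto\prod_i(1+a_i(\sigma)\varepsilon_i)$. Writing $\varepsilon_I=\prod_{i\in I}\varepsilon_i$, the image of $\theta$ in this algebra is
\begin{equation}\label{eq:jet}
\sum_I\partial(a_I)\theta\cdot\varepsilon_I .
\end{equation}

\section{Heisenberg characters}\label{sec:heis}

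We keep the pure grid $X$ and the matrix $M$. Fix $1\le j\le k$. For each $i<j$, choose distinct $p_i^0,p_i^1\in X_i$, and take $a_i=\chi_{p_i^1}-\chi_{p_i^0}$. Choose $u,w\in\Fl^r$, and assume that
\begin{equation}\label{eq:flat}
\partial(a_I)M\cdot u=0\quad\text{and}\quad w^\top\cdot\partial(a_I)M=0\quad\text{for all }I\subseteq\{1,\dots,j-1\}.
\end{equation}
This is automatic for $I=\emptyset$, so there is no condition if $j=1$.

\subsection{The construction}
Take $B$ to be the $R$-algebra $\Fl[\varepsilon_1,\dots,\varepsilon_{j-1}]/(\varepsilon_i^2)_i$, and take $W=W_B=V\otimes B$. Take $\operatorname{top}\colon B\to\Fl$ to be the coefficient of $\varepsilon_1\cdots\varepsilon_{j-1}$. The pairing
\[
\langle y\otimes b,\,y'\otimes b'\rangle=\operatorname{top}(bb')\cdot\langle y,y'\rangle
\]
identifies $W^\vee$ with $V\otimes B$, where $G$ now acts on $B$ by $\prod_i(1-a_i\varepsilon_i)$.

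By \eqref{eq:jet} and \eqref{eq:flat}, the vector $u$ is in the kernel of $M$ on $B^r$, and the functional $y\mapsto\operatorname{top}(w^\top y)$ vanishes on the image. They therefore give classes in $\mathscr{S}(B)$ and $\mathscr{S}^\vee(B)$. Choose cocycles $\Phi$ and $\Psi$ representing these. Naturality, applied to the residue map $B\to\Fl$ and to the inclusion $\Fl\to B$ of the socle, shows that they reduce to $\phi_u$ and $\psi_w$ modulo the maximal ideal of $B$.

The class of $\Phi\cup\Psi$ in $H^2(G_F,\mu_\ell)$ is locally trivial everywhere, so $\Phi\cup\Psi=dc$ for some $c\in C^1(G_F,\mu_\ell)$. For each $v\notin\Sigma$, we also choose a local cochain $c_v$ with $dc_v=\Phi\cup\Psi$. If $v\notin P$, we take $c_v$ to be unramified. If $v\in P$, we write $\Phi|_{G_v}=dy_v$ with $y_v\in W$ and take $c_v=y_v\cup\Psi$. The cocycle
\[
\kappa_v=c|_{G_v}-c_v
\]
defines a class in $F_v^\times/(F_v^\times)^\ell$, which is unramified for almost all $v$. By Notation \ref{notat:basic}(1), we may change $c$ by a global Kummer cocycle so that $\kappa_v$ is unramified for all $v\notin\Sigma$. We take $c$ to be any cochain with this property.

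The identity $dc=\Phi\cup\Psi$ shows that
\begin{equation}\label{eq:action}
\sigma\cdot(y,\zeta)=\Big(\sigma y-\Phi(\sigma),\ \ \zeta+c(\sigma)-\big\langle\sigma y-\Phi(\sigma),\Psi(\sigma)\big\rangle\Big)
\end{equation}
defines an action of $G_{F_1}$ on the set $W\times\mu_\ell$. This action commutes with translation by $\mu_\ell$.

\begin{defn}
Given a marking $\iota$, take $\pi$ to be the summand of $\mathbb{C}[W\times\mu_\ell]$ on which translation by $\zeta\in\mu_\ell$ acts as $e(\iota(\zeta))$. We call $\pi$ a \emph{Heisenberg representation}. For a marked prime $q=(\mfq,\iota)$, we write $\pi(q)$ for the trace of $\sigma_\mfq$ on $\pi$.
\end{defn}

The representation $\pi$ permutes a set of lines indexed by $W$, so it is a sum of monomial representations. Its degree and the order of its image are $O_j(1)$. It is unramified away from the primes over $\Sigma$ and over the $p_i^0$ and $p_i^1$.

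\begin{prop}\label{prop:governing}
Choose $q,q'\in X_m$ with $m\ge j$, and define $\pi$ using the marking of $X_m$. Then $|\pi(q)|=1$ and
\[
e\Big(w^\top\cdot\partial(a_1,\dots,a_{j-1},\chi_q-\chi_{q'})M\cdot u\Big)=\pi(q)\,\overline{\pi(q')}.
\]
\end{prop}

\begin{proof}
Take $\mfq$ and $\mfq'$ to be the underlying primes. Since $\sigma_\mfq-1$ is invertible on $W$, the map $y\mapsto\sigma_\mfq y-\Phi(\sigma_\mfq)$ has $y_\mfq$ as its only fixed point. Over this point, \eqref{eq:action} is translation by $\kappa_\mfq(\sigma_\mfq)$. So
\begin{equation}\label{eq:trace}
\pi(q)=e\big(\iota(\kappa_\mfq(\sigma_\mfq))\big).
\end{equation}

We may assume $q\ne q'$. Take $a=\chi_q-\chi_{q'}$, and extend $B$ to $B[\varepsilon]/(\varepsilon^2)$ using the factor $1+a\varepsilon$. Consider the connecting map $H^1(\mathscr{C}(B))\to H^2(\mathscr{C}(B))$ attached to
\[
0\to B\xrightarrow{\ \varepsilon\ }B[\varepsilon]/(\varepsilon^2)\to B\to0 .
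\]
We pair the image of $\Phi$ with $\Psi$ and compute the result in two ways. In terms of $M$, the connecting map is the coefficient of $\varepsilon$ in $M$. By \eqref{eq:jet}, the result is $w^\top\cdot\partial(a_1,\dots,a_{j-1},a)M\cdot u$.

In terms of cochains, the image of $\Phi$ is $(a\cup\Phi,(0)_{v\in\Sigma})$, since $\Phi|_{G_v}$ lies in $\mathscr{Z}_v\otimes B$. In \eqref{eq:PT}, we may take $\eta=-a\cup c$. The terms with $v\in\Sigma$ vanish because $a|_{G_v}=0$. For $v\in P$, we may take $z_v=-a\cup y_v$, and the term is $\inv_v(a\cup\kappa_v)$. For the remaining $v$, the cocycle $z_v\cup\Psi+a\cup c_v$ is unramified and so has invariant $0$, and the term is again $\inv_v(a\cup\kappa_v)$.

Outside $\Sigma$, each $\kappa_v$ is unramified, and $a$ ramifies only at $\mfq$ and $\mfq'$. By \eqref{eq:marked}, the sum equals $\iota(\kappa_\mfq(\sigma_\mfq))-\iota(\kappa_{\mfq'}(\sigma_{\mfq'}))$. The proposition follows from \eqref{eq:trace}.
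\end{proof}

\subsection{Orthogonality}
Suppose $\sigma,\sigma'\in G_{F_1}$ act trivially on $W$. From \eqref{eq:action}, their commutator acts on $W\times\mu_\ell$ as translation by
\begin{equation}\label{eq:commutator}
\pm\big(\langle\Phi(\sigma),\Psi(\sigma')\rangle-\langle\Phi(\sigma'),\Psi(\sigma)\rangle\big).
\end{equation}
If this is nonzero, the commutator acts on $\pi$ as a scalar other than $1$.

\begin{defn}\label{defn:degenerate}
Take $U$ to be the kernel of the restriction map $H^1(G_F,V)\to H^1(G_K,V)$. This group has bounded order. For $j\ge2$ and $u\ne0$, we call $(u,w)$ \emph{$j$-degenerate} if either
\begin{itemize}
\item $\psi_w=\alpha\phi_u$ for some $\alpha\in\EE$ with $\alpha^*=(-1)^j\alpha$, or
\item $j=2$, and both $\phi_u$ and $\psi_w$ lie in $U$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:orthogonal}
Suppose that $j\ge2$, that $u\neq0$, and that $(u,w)$ is not $j$-degenerate. Then $\pi$ has no constituent in common with any Artin representation of $G_{F_1}$ that is unramified at the primes over $p_1^1$.
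\end{prop}

\begin{proof}
Take $Q\subseteq V\oplus V$ to be the graph of $\alpha$ if $\psi_w=\alpha\phi_u$ with $\alpha\in\EE$, and take $Q=V\oplus V$ otherwise. The values of any cocycle representing $(\phi_u,\psi_w)$ span a submodule of $V\oplus V$. This submodule contains $Q$, since every $\EE$-linear form that vanishes on it gives a relation between $\phi_u$ and $\psi_w$. Define a bilinear form on $V\oplus V$ by
\[
\beta\big((y_1,y_2),(y_1',y_2')\big)=\langle y_1,y_2'\rangle+(-1)^j\langle y_1',y_2\rangle .
\]
This is nondegenerate, and its restriction to the graph of $\alpha$ is $\langle y_1,(\alpha-(-1)^j\alpha^*)y_1'\rangle$. So $\beta$ is nondegenerate on $Q$ in both cases.

Write $Z=(\Phi,\Psi)$, and use a bar for reduction modulo the maximal ideal of $B$. Say that $\sigma\in G_K$ has \emph{type} $(I,y)$ if it acts trivially on $W$ and
\[
Z(\sigma)=\big(\varepsilon_IY_1,\ (-1)^{\#I}\varepsilon_IY_2\big)\quad\text{with }(\overline{Y}_1,\overline{Y}_2)=y.
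\]
For $i<j$, choose $\tau_i$ in the inertia group at $p_i^1$ with $a_i(\tau_i)=1$. This element lies in $G_K$ and acts on $W\oplus W^\vee$ as $(1+\varepsilon_i,1-\varepsilon_i)$. We have three ways of producing types.
\begin{enumerate}
\item Given $\sigma\in G_K$, multiplying it by suitable powers of the $\tau_i$ gives an element of type $(\emptyset,\overline{Z}(\sigma))$.
\item If $\sigma$ has type $(I,y)$ and $i\notin I$, then $\tau_i\sigma\tau_i^{-1}\sigma^{-1}$ has type $(I\cup\{i\},y)$, since $Z$ takes the value $(\tau_i-1)Z(\sigma)$ on it.
\item Since $p_i^1$ is silent, there is a cocycle $Z_i$ cohomologous to $Z$ with $Z_i(\tau_i)=0$. For $\gamma\in G_F$, the element $\gamma\tau_i\gamma^{-1}\tau_i^{-1}$ acts trivially on $W$, and $Z$ takes the value $(1-\tau_i)Z_i(\gamma)$ on it. So it has type $(\{i\},-\overline{Z}_i(\gamma))$. Products of such elements give the type $(\{i\},y)$ for every $y\in Q$.
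\end{enumerate}

We claim that some $\sigma'$ has type $(\{2,\dots,j-1\},y')$ with $y'$ a nonzero element of $Q$. For $j\ge3$, this follows from (3) and (2). For $j=2$, it follows from (1), since $\overline{Z}(G_K)$ lies in $Q$ and is nonzero by the second part of Definition \ref{defn:degenerate}.

Choose $y\in Q$ with $\beta(y,y')\ne0$, and use (3) to choose $\sigma$ of type $(\{1\},y)$. Then \eqref{eq:commutator} equals $\pm\beta(y,y')$, so the commutator of $\sigma$ and $\sigma'$ acts on $\pi$ as a scalar other than $1$. This commutator lies in the normal subgroup of $G_F$ generated by the inertia groups over $p_1^1$, because $\sigma$ does. It therefore acts trivially on any representation unramified at the primes over $p_1^1$.
\end{proof}

\section{A large sieve}\label{sec:sieve}

The next result is a variant of the large sieve of Lemke Oliver and Smith \cite{LOS}. We add smooth Selberg weights, handled as in \cite[Appendix D]{GT}, so that no logarithm is lost when $t=1$. For an Artin representation $\pi$ of $G_{F_1}$, we write $\pi(\mfq)$ for the trace of Frobenius at an unramified prime $\mfq$, and we take $\pi(\mfq)=0$ at ramified primes.

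\begin{prop}\label{prop:sieve}
Given $D\ge1$, there is $C_D>0$ with the following property. Take $\pi_1,\dots,\pi_m$ to be sums of monomial representations of $G_{F_1}$, each with degree and image of size at most $D$. Suppose that the product of the norms of the ramified primes of each $\pi_i$ is at most $Q$. Suppose also that each $\pi_i$ shares a constituent with $\pi_{i'}$ for at most $D$ indices $i'$.

Choose an integer $t\ge1$ and $Y\ge2$ with $Y^t\ge(2mQ)^{C_D}$. Then, for any set $\mathscr{Q}$ of primes of $F_1$ with norms in $(Y/2,Y]$,
\[
\sum_{i\le m}\Big|\sum_{\mfq\in\mathscr{Q}}\pi_i(\mfq)\Big|^{2t}\ll_{D,t}\frac{Y^{2t}}{(\log Y)^{t+1}}.
\]
\end{prop}

\begin{proof}
We may assume $Y$ is large. Redefine $\pi_i(\mfq)$ to be $0$ for $|\mfq|\le(2D)^8$, and extend $\pi_i$ to a completely multiplicative function on ideals. Then
\[
\Big(\sum_{\mfq\in\mathscr{Q}}\pi_i(\mfq)\Big)^t=\sum_\mfn b_\mfn\pi_i(\mfn),\qquad\sum_\mfn|b_\mfn|^2\ll_t(Y/\log Y)^t,
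\]
where $b_\mfn$ does not depend on $i$ and is supported on products of $t$ primes in $\mathscr{Q}$.

Take $z=Y^{1/100}$. Fix a smooth real function $h$ supported in $[-1,1]$ with $h(0)=1$, and take
\[
\vartheta(\mfn)=\Big(\sum_{\mfd\mid\mfn}\mu(\mfd)\,h\Big(\frac{\log|\mfd|}{\log z}\Big)\Big)^2 .
\]
Also fix a smooth $h_0\ge0$ with compact support in $(0,2)$ that equals $1$ on $[2^{-t},1]$. The weight $\vartheta(\mfn)h_0(|\mfn|/Y^t)$ is nonnegative and equals $1$ on the support of $b_\mfn$. By duality, the sum in the proposition is at most
\[
\sum_\mfn|b_\mfn|^2\cdot\max_i\sum_{i'}|S_{ii'}|,\qquad\text{where}\quad S_{ii'}=\sum_\mfn\vartheta(\mfn)h_0(|\mfn|/Y^t)\,\pi_i(\mfn)\overline{\pi_{i'}(\mfn)}.
\]
So it suffices to show that $\sum_{i'}|S_{ii'}|\ll_{D,t}Y^t/\log Y$.

Suppose first that $\pi_i$ and $\pi_{i'}$ share no constituent. By Mackey's formula, $L(\cdot,\pi_i\otimes\overline{\pi}_{i'})$ is a product of $L$-functions of nontrivial finite order Hecke characters. It is thus entire, and it has conductor $(2Q)^{O_D(1)}$. On the half-plane of real part at least $3/4$, it differs from the Dirichlet series of $\pi_i(\mfn)\overline{\pi_{i'}(\mfn)}$ by an absolutely convergent Euler product of size at most $(2Q)^{O_D(1)}$. Expand $\vartheta$ as a sum of $O(z^2)$ divisibility conditions. Since $|\pi_i(\mfd)\pi_{i'}(\mfd)|\le|\mfd|^{1/4}$, Mellin inversion and the convexity bound give
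\[
S_{ii'}\ll_{D,t}z^2\,(2Q)^{O_D(1)}\,Y^{3t/4}.
\]
The sum over these $i'$ is acceptable if $C_D$ is large enough.

For the remaining $i'$, of which there are at most $D$, we use absolute values. Write $e^xh(x)=\int_{\mathbb{R}}\widehat{h}(y)e^{-\sqrt{-1}xy}dy$, where $\widehat{h}$ decays rapidly. Substituting this into $\vartheta$ and applying the Cauchy--Schwarz inequality gives
\[
\vartheta(\mfn)\ll\int_{\mathbb{R}}|\widehat{h}(y)|\prod_{\mfq\mid\mfn}f_y(\mfq)\,dy,\qquad f_y(\mfq)=\min\Big(2,\,(1+|y|)\frac{\log|\mfq|}{\log z}\Big)^2.
\]
By Mertens' theorem, $\sum_{|\mfq|\le2Y^t}f_y(\mfq)/|\mfq|\ll\log(t(2+|y|))$. The standard upper bound for sums of nonnegative multiplicative functions \cite[Theorem III.3.5]{Ten} then gives
\[
\sum_{|\mfn|\le2Y^t}|\pi_i(\mfn)\pi_{i'}(\mfn)|\prod_{\mfq\mid\mfn}f_y(\mfq)\ll_{D,t}\frac{Y^t}{\log Y}\,(2+|y|)^{O_D(1)}.
\]
Integrating over $y$ shows that $S_{ii'}\ll_{D,t}Y^t/\log Y$.
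\end{proof}

\section{Higher Selmer groups in grids}\label{sec:grids}

\subsection{From the second level onward}
In this subsection, we fix $k\ge2$ and $\gamma>0$. We take $X$ to be a grid with $k$ factors such that $Q_A$ and the height of $\chi_0$ are at most $H$. We assume the norms in $X_i$ lie in $(Y_i/2,Y_i]$, where $H^\gamma\le Y_i\le H$. The letters $C$ and $\eta$ denote positive constants that depend only on $F,\ell,g,k$, and $\gamma$.

For each $j$, fix an additive character $e_j$ of $\OO/\omega^{j+1}$ satisfying $e_j(a\omega^j)=e(a)$.

\begin{prop}\label{prop:cancel}
Suppose $X$ is pure and $2\le j\le k$. Choose $u,w\in(\OO/\omega^{j+1})^r$ whose reductions $\bar u,\bar w$ modulo $\omega$ satisfy $\bar u\ne0$ and are not $j$-degenerate. Then, for any functions $b_i$ on $X_i$ of magnitude at most $1$,
\[
\Big|\sum_{x\in X}e_j\big(w^\top M(x)u\big)\prod_{i\le k}b_i(p_i)\Big|\le e^{Cs}H^{-\eta}\prod_{i\le k}Y_i .
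\]
\end{prop}

\begin{proof}
Fix $p_{j+1},\dots,p_k$. Color each point $p=(p_1,\dots,p_{j-1})$ by the list of vectors
\[
\partial\big((\chi_{p_i}-\chi_{p_i^*})_{i\in I}\big)M\cdot\bar u\quad\text{and}\quad\bar w^\top\cdot\partial\big((\chi_{p_i}-\chi_{p_i^*})_{i\in I}\big)M\qquad\text{for }I\subseteq\{1,\dots,j-1\}.
\]
There are at most $\ell^{2^jr}\le e^{Cs}$ colors, so we may restrict $p$ to a single color. By multilinearity, a cube in $X_1\times\dots\times X_{j-1}$ whose vertices all have this color satisfies \eqref{eq:flat} for $(\bar u,\bar w)$.

Take $S$ to be the sum over $p$ of this color and $q\in X_j$, and take $J=2^{j-1}$. Apply H\"older's inequality in $q$, and then apply the Cauchy--Schwarz inequality to duplicate each of $p_1,\dots,p_{j-1}$. Since $\#X_i\ll Y_i$, this gives
\begin{equation}\label{eq:box}
\Big(\frac{|S|}{Y_1\cdots Y_j}\Big)^J\ll_k\frac{1}{(Y_1\cdots Y_{j-1})^2\,Y_j}\sum_{\square}\Big|\sum_{q\in X_j}e_j(f_\square(q))\Big|.
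\end{equation}
Here $\square$ runs over the cubes $(p_i^0,p_i^1)_{i<j}$ whose vertices have the given color, and $f_\square(q)$ is the alternating sum of $w^\top M(p,q,p_{j+1},\dots,p_k)u$ over the vertices $p$ of $\square$.

The cubes with $p_i^0=p_i^1$ for some $i$ contribute $O_k(H^{-\gamma})$ to \eqref{eq:box}. Every other cube has a Heisenberg representation $\pi_\square$. By \eqref{eq:difference} and Proposition \ref{prop:governing}, the function $e_j(f_\square(q))$ is $\pi_\square(q)$ times a constant of magnitude $1$.

Fix all the coordinates of $\square$ except $p_1^1$. As $p_1^1$ varies, we get $O(Y_1)$ representations. No two of them share a constituent by Proposition \ref{prop:orthogonal}. The ramified primes of each have total norm $H^{O(k)}$, and the elements of $X_j$ give distinct primes of $F_1$ of the same norm. So Proposition \ref{prop:sieve} applies with some $t$ depending only on $F,\ell,g,k,\gamma$. With H\"older's inequality, it gives
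\[
\sum_{p_1^1}\Big|\sum_{q\in X_j}\pi_\square(q)\Big|\ll_{k,\gamma}Y_1^{1-1/2t}\,Y_j .
\]
The right side of \eqref{eq:box} is therefore $O_{k,\gamma}(H^{-\gamma/2t})$, and the proposition follows.
\end{proof}

\begin{defn}
We call a twist $\chi$ \emph{exceptional} if $r_{\omega^{k+1}}(A^\chi)>\rho(A)$. A \emph{weight} on $X$ is a function $\nu\ge0$ that is an integral of functions $\prod_ib_i(p_i)$ with $|b_i|\le1$ against a complex measure of total variation at most $2$.
\end{defn}

\begin{prop}\label{prop:grid}
There is $C_0>0$ depending only on $F,\ell,g$ so that, for any grid $X$ as above and any weight $\nu$, we have both
\begin{align}
\sum_{\chi(x)\textup{ exceptional}}\nu(x)&\le C_0\,\ell^{-k/2}\sum_{x\in X}\nu(x)\,\ell^{\,r_{\omega^2}(A^{\chi(x)})}+e^{Cs}H^{-\eta}\prod_iY_i,\label{eq:gridA}\\
\sum_{\chi(x)\textup{ exceptional}}\nu(x)&\le C_0\,\ell^{-k/2}\sum_{x\in X}\nu(x)+e^{Cs^2}H^{-\eta}\prod_iY_i.\label{eq:gridB}
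\end{align}
\end{prop}

\begin{proof}
We may assume $X$ is pure. Take $n_j(x)$ to be the number of $u\in(\OO/\omega^j)^r$ with $\bar u\ne0$ and $M(x)u=0$. By Proposition \ref{prop:matrix},
\[
n_j(x)=\#(\Sel A^{\chi(x)})[\omega^j]-\#(\Sel A^{\chi(x)})[\omega^{j-1}].
\]
For $2\le j\le k$, orthogonality of characters gives
\[
n_{j+1}(x)=\ell^{-r}\sum_{\substack{u\bmod\omega^{j+1}\\ \bar u\ne0}}\ \sum_{\bar w\in\Fl^r}\Big(\ell^{-jr}\sum_{\substack{w\bmod\omega^{j+1}\\ w\text{ lifts }\bar w}}e_j\big(w^\top M(x)u\big)\Big).
\]
The expression in parentheses has magnitude $1$ if $M(x)u\equiv0\bmod\omega^j$, and otherwise it is $0$. The first case occurs for $\ell^rn_j(x)$ values of $u$.

Take $d_j$ to be the largest number of $\bar w$ that form a $j$-degenerate pair with a given $\bar u\ne0$. The degenerate pairs contribute at most $d_jn_j(x)$. Applying Proposition \ref{prop:cancel} to the other pairs, of which there are at most $e^{Cs}$, gives
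\begin{equation}\label{eq:recursion}
\sum_x\nu(x)n_{j+1}(x)\le d_j\sum_x\nu(x)n_j(x)+e^{Cs}H^{-\eta}\prod_iY_i .
\end{equation}

Write $\rho=\rho(A)$. Each $d_j$ is $O(1)$. For $j\ge3$, we have $d_j\le2^\rho$ if $\ell=2$, and $d_jd_{j+1}\le\#\EE\le\ell^{2\rho+1}$ if $\ell$ is odd. So $d_2\cdots d_k\ll\ell^{(\rho+1/2)k}$, and iterating \eqref{eq:recursion} gives
\begin{equation}\label{eq:moment}
\sum_x\nu(x)n_{k+1}(x)\ll\ell^{(\rho+1/2)k}\sum_x\nu(x)n_2(x)+e^{Cs}H^{-\eta}\prod_iY_i ,
\end{equation}
with an implied constant that does not depend on $k$. On the other hand, if $\chi(x)$ is exceptional, then
\begin{equation}\label{eq:lower}
n_{k+1}(x)\ge\tfrac12\,\ell^{(\rho+1)(k+1-i)}\cdot\#(\Sel A^{\chi(x)})[\omega^i]\qquad\text{for }i=1,2.
\end{equation}
Since $\#(\Sel A^{\chi(x)})[\omega]=\ell^r$ for every $x$, the case $i=1$ and \eqref{eq:moment} give \eqref{eq:gridA}.

For \eqref{eq:gridB}, split each $X_i$ into at most $\ell^{r^2}$ parts according to the value of $\partial(\chi_p-\chi_{p_i^*})M$. By \eqref{eq:difference}, the matrix $M(x)$ is constant modulo $\omega^2$ on each product of parts. So $\#(\Sel A^{\chi(x)})[\omega^2]$ is constant there too. We apply \eqref{eq:moment} to the restriction of $\nu$ to each product and use the case $i=2$ of \eqref{eq:lower}.
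\end{proof}

\subsection{The second level}
In the range of Theorem \ref{thm:main}, $s$ may be a constant multiple of $\log H$. Then \eqref{eq:gridB} is useless, and we need to bound the main term of \eqref{eq:gridA}. Varying two more primes is enough for this.

\begin{prop}\label{prop:second}
There is $C_1>0$ depending only on $F,\ell,g$ with the following property. Take $X=X_1\times X_2$ to be a grid, with the norms in $X_i$ lying in $(Y_i/2,Y_i]$. Partition $\Sigma$ as $\Sigma_1\cup\Sigma_2$, where $\Sigma_1$ contains $\Vo$ and the bad primes, and suppose $\#\Sigma_2\le n$. Take $Q$ to be the product of the norms of the primes in $\Sigma_1$, and suppose $Y_1,Y_2\ge Q^{C_1}$. Then
\[
\sum_{x\in X}\ell^{\,r_{\omega^2}(A^{\chi(x)})}\ll_n\frac{Y_1}{\log Y_1}\cdot\frac{Y_2}{\log Y_2}.
\]
\end{prop}

\begin{proof}
After splitting $X$ into $O_n(1)$ grids, we may assume that the marking and the restrictions $\chi_p|_{G_v}$ for $v\in\Vo\cup\Sigma_2$ are constant on each $X_i$. For $v\in\Sigma_1\setminus\Vo$, choose a generator $\varpi_v$ of $v$ in the ring of $\Vo$-integers. Take $\Omega$ to be the Galois group over $F_1$ of the field generated by the $\ell^{th}$ roots of these elements. By \eqref{eq:marked} and the reciprocity law for $\chi_p\cup\varpi_v$, the image of $\sigma_\mfp$ in $\Omega$ determines $\chi_p|_{G_v}$. Sorting by this image thus splits $X$ into pure grids $X_1(\alpha_1)\times X_2(\alpha_2)$ with $\alpha_1,\alpha_2\in\Omega$.

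Consider the pairs $z=(\phi,\psi)$ in $H^1(G_{\Sigma_1},V)^2$ whose cup product vanishes in $H^2(G_F,\mu_\ell)$. By \eqref{eq:trivial}, there are $Q^{O(1)}$ of them. For each one, fix representative cocycles and a cochain $c$ as in Section \ref{sec:heis} with $j=1$, adjusted to be unramified outside $\Sigma_1$. Using the marking of $X_i$, we get a Heisenberg representation $\pi_{z,i}$ unramified outside $\Sigma_1$. It does not depend on $(\alpha_1,\alpha_2)$.

Call $z$ \emph{generic} if it maps $G_K$ onto $V\oplus V$. This holds unless some nontrivial $\EE$-linear combination of $\phi$ and $\psi$ lies in $U$.

On one of the pure grids, write $M(x)\equiv\omega M_1(x)\bmod\omega^2$, with $M_1(x)$ a matrix over $\Fl$. Then $r_{\omega^2}(A^{\chi(x)})=\dim\ker M_1(x)$. Take $U_1$ and $U_2$ to be the spaces of $u$ and of $w$ for which $\phi_u$ and $\psi_w$, respectively, are unramified on $\Sigma_2$. They have codimension at most $2gn$ in $\Fl^r$, so
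\[
\#\ker M_1(x)\ll_n\#\{u\in U_1:\ w^\top M_1(x)u=0\text{ for all }w\in U_2\}=\frac1{\#U_2}\sum_{u\in U_1}\sum_{w\in U_2}e\big(w^\top M_1(x)u\big).
\]
There are $O(\#U_1+\#U_2)$ pairs $(u,w)$ for which $z=(\phi_u,\psi_w)$ is not generic. These contribute $O_n(1)$ for each $x$, which is acceptable. For the other pairs, \eqref{eq:difference} and Proposition \ref{prop:governing} show that $e(w^\top M_1(x)u)$ equals $\pi_{z,1}(p_1)\pi_{z,2}(p_2)$ times a constant of magnitude $1$. Their total contribution over all the pure grids is therefore at most
\begin{equation}\label{eq:generic}
\sum_{z\text{ generic}}\ \prod_{i=1}^2\ \sum_{\alpha\in\Omega}\Big|\sum_{p\in X_i(\alpha)}\pi_{z,i}(p)\Big|\ \le\ \prod_{i=1}^2\Big(\sum_{z\text{ generic}}\ \sum_{\lambda}\Big|\sum_{p\in X_i}(\pi_{z,i}\otimes\lambda)(p)\Big|^2\Big)^{1/2}.
\end{equation}
Here $\lambda$ runs over the $Q^{O(1)}$ characters of $\Omega$, and we have used the Cauchy--Schwarz inequality and Parseval's identity.

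We claim that each $\pi_{z,i}\otimes\lambda$ in \eqref{eq:generic} shares a constituent with only $O(1)$ of the others. Take $K_z$ to be the fixed field of the kernel of $z$ on $G_K$. The elements of $G_{K_z}$ act on $\pi_{z,i}\otimes\lambda$ as scalars. Since $z$ is generic, \eqref{eq:commutator} shows that any other element of $G_K$ has a commutator with some element of $G_K$ that acts as a scalar other than $1$. Such an element is not scalar on any constituent. So a constituent shared with $\pi_{z',i}\otimes\lambda'$ forces $K_{z'}=K_z$. This leaves $O(1)$ choices for $z'$, as $K_z/F$ is a Galois extension of bounded degree. Given $z'$, the constituent also determines $\lambda'$ on $G_{K_z}$, which leaves $O(1)$ choices for $\lambda'$. This proves the claim.

For $C_1$ large enough, Proposition \ref{prop:sieve} with $t=1$ now bounds the $i^{th}$ factor on the right of \eqref{eq:generic} by $O(Y_i/\log Y_i)$.
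\end{proof}

\section{Gridding}\label{sec:gridding}

\subsection{Silent prime factors}
A \emph{window} is an interval $I=(H^a,H^b]$, where $0<2a\le b\le1/4$ and where $a$ and $b$ do not depend on $A$ or $H$. Take $L(I)$ to be the sum of $1/|p|$ over the silent marked primes with norm in $I$.

\begin{prop}\label{prop:silent}
If $H\ge Q_A^C$ with $C$ large in terms of $F,\ell,g$, and $a$, then $L(I)\asymp\log(b/a)$.
\end{prop}

\begin{proof}
The upper bound is Mertens' theorem. For the lower bound, take $\mathscr{K}\subseteq\Gal(K/F)$ to be the conjugacy class of an element as in Assumption \ref{ass:main}, and take $D_K\le Q_A^{O(1)}$ to be the absolute discriminant of $K$. By \cite[Theorem 1.1]{TZ}, once $y$ exceeds a suitable power of $D_K$, the number of primes of norm at most $y$ with Frobenius class $\mathscr{K}$ is
\[
\gg\operatorname{Li}(y)-\operatorname{Li}(y^{\beta}).
\]
Here $\beta$ is the exceptional zero of $\zeta_K$, and the second term is omitted if there is none.

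By \cite[Lemma 8]{Sta}, a real zero of $\zeta_K$ within $(4\,[K:\QQ]!\,\log D_K)^{-1}$ of $1$ is a zero of the zeta function of a quadratic subfield. By \cite{OAI2,Guo}, a real zero $\beta<1$ of the $L$-function of a primitive quadratic character of conductor $q$ satisfies $(1-\beta)\log q\ge c$ for an absolute constant $c>0$. Hence $1-\beta\gg1/\log D_K$. The count of primes is thus $\gg y/\log y$ for $y\ge Q_A^{O(1)}$, and the result follows by partial summation.
\end{proof}

From the description of twists in terms of marked primes and the Selberg--Delange method, we have
\begin{equation}\label{eq:count}
\#\XX(H)\sim c\,H(\log H)^{\kappa-1}\quad\text{with }c>0\text{ and }\kappa=\frac{\ell-1}{[F_1:F]}\ge1;
\end{equation}
compare \cite[Proposition 8.1]{Smi2}. In particular, $\#\XX(H/y)\ll\#\XX(H)/y$ for $y\ge1$.

Choose $\chi$ uniformly at random from $\XX(H)$, with $H$ large. By \eqref{eq:count}, a marked prime $p$ in the window $I$ occurs in $\chi$ with probability $(1+O(b))/|p|$. Two distinct ones occur together with probability at most $(1+O(b))/|p||p'|$. Take $n_I(\chi)$ to be the number of silent marked primes in $I$ that occur in $\chi$. Chebyshev's inequality gives
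\begin{equation}\label{eq:cheb}
\Pr\big(n_I(\chi)<(1-\theta)L(I)\big)\ll\theta^{-2}\big(b+L(I)^{-1}\big)\qquad\text{for }0<\theta<1.
\end{equation}
Next, take $h_{\gamma_0}(\chi)$ to be the product of the norms at most $H^{\gamma_0}$ of marked primes occurring in $\chi$. The mean of $\log h_{\gamma_0}(\chi)$ is $O(\gamma_0\log H)$, so
\begin{equation}\label{eq:smooth}
\Pr\big(h_{\gamma_0}(\chi)>H^{\beta_0}\big)\ll\gamma_0/\beta_0\qquad\text{for }\beta_0>0.
\end{equation}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to bound the proportion of exceptional twists by $O(\epsilon)$ for small $\epsilon$. Using Proposition \ref{prop:silent}, we choose parameters in the following order.
\begin{enumerate}
\item Choose disjoint windows $J_1,J_2$ below $H^\epsilon$ with $L(J_i)\ge1/\epsilon$. Suppose both lie above $H^{a_0}$.
\item Take $\beta_0=a_0/4C_1$ and $\gamma_0=\epsilon\beta_0$, where we assume $C_1\ge1$. Take $C_2$ to be the implied constant of Proposition \ref{prop:second} for $n=1/\gamma_0$.
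\item Choose $k\ge2$ with $C_0C_2\,\ell^{-k/2}\le\epsilon$.
\item Choose disjoint windows $I_1,\dots,I_k$ below $H^{\gamma_0/k^3}$ with $L(I_i)\ge k^3/\epsilon$. Suppose they all lie above $H^\gamma$.
\item Take $H\ge Q_A^C$, with $C$ large in terms of all the previous choices.
\end{enumerate}
Call $\chi\in\XX(H)$ \emph{typical} if $n_{J_i}(\chi)\ge\frac12L(J_i)$ for $i\le2$, if $n_{I_i}(\chi)\ge(1-\frac1k)L(I_i)$ for $i\le k$, and if $h_{\gamma_0}(\chi)\le H^{\beta_0}$. By \eqref{eq:cheb} and \eqref{eq:smooth}, all but a proportion $O(\epsilon)$ of the twists are typical.

Take $\Lambda=L(J_1)L(J_2)\prod_iL(I_i)$. A typical twist has at least $\Lambda/16$ expressions of the form
\begin{equation}\label{eq:expression}
\chi=\chi_0+\chi_{q_1}+\chi_{q_2}+\chi_{p_1}+\dots+\chi_{p_k},
\end{equation}
where $q_i$ and $p_i$ are silent marked primes in $J_i$ and $I_i$, where $\chi_0$ is unramified at these primes, and where $h_{\gamma_0}(\chi_0)\le H^{\beta_0}$. So we need to show that there are $O(\epsilon\Lambda\cdot\#\XX(H))$ such expressions with $\chi$ exceptional and of height at most $H$.

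Cut each $J_i$ into intervals $(Y_i'/2,Y_i']$, and cut each $I_i$ into intervals $(Y_i/(1+\frac1k),Y_i]$, truncating the lowest interval in each window. Fix one interval from each window. Take $X_i$ to be the set of silent marked primes in the interval chosen from $I_i$, and take $\mathbf{Y}=Y_1'Y_2'\prod_iY_i$. In \eqref{eq:expression}, the height of $\chi_0$ is at most $12H/\mathbf{Y}$. So there are $O(\#\XX(H)/\mathbf{Y})$ choices for $\chi_0$. Fix one, and discard the primes where it ramifies.

For each $(q_1,q_2)$, apply \eqref{eq:gridA} with $\nu=1$ to the grid of $(p_1,\dots,p_k)$ with base $\chi_0+\chi_{q_1}+\chi_{q_2}$. For this grid,
\[
s\ll\log Q_A+\frac{\log H}{\log\log H},
\]
so the error term is at most $H^{-\eta/2}\prod_iY_i$ by the last of our choices.

Now sum the main term over $(q_1,q_2)$, with $(p_1,\dots,p_k)$ held fixed. We apply Proposition \ref{prop:second} with base $\chi_0+\sum_i\chi_{p_i}$, taking $\Sigma_2$ to be the set of primes of norm above $H^{\gamma_0}$ where $\chi_0$ ramifies. We have $\#\Sigma_2\le1/\gamma_0$. We also have $Q\ll Q_AH^{2\beta_0}$, so $Q^{C_1}\le H^{a_0}$, and the proposition applies. The number of exceptional expressions with this $\chi_0$ and these intervals is therefore at most
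\[
\epsilon\cdot\frac{Y_1'}{\log Y_1'}\cdot\frac{Y_2'}{\log Y_2'}\cdot\prod_i\#X_i\ +\ H^{-\eta/2}\,\mathbf{Y}.
\]

We multiply by the number of choices of $\chi_0$ and sum over the intervals. The sum of $1/\log Y_i'$ over the intervals in $J_i$ is $O(L(J_i))$ by Proposition \ref{prop:silent}. The sum of $\#X_i/Y_i$ over the intervals in $I_i$ is at most $L(I_i)$. Since there are $O_k((\log H)^{k+2})$ choices of intervals, the total is $O(\epsilon\Lambda\cdot\#\XX(H))$, as needed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
We take $\Vo=\{2,\infty\}$, and we take $\chi_p$ to be the character of $\QQ(\sqrt p)$. Choose $k\ge2$ with $C_02^{-k/2}\le\epsilon$. Choose disjoint windows $I_1,\dots,I_k$ below $H^{\epsilon/k^3}$ with $L(I_i)\ge k^3/\epsilon$, and suppose they lie above $H^\gamma$. This determines $\eta$. We take $\delta=\min(\gamma,\eta)/10$.

Take $\mathscr{A}$ to be the set of integers in the theorem. If $n$ is prime to $q$, it divides $\#\mathscr{A}/n+O(1)$ of them. By the inequalities of Chebyshev and Markov, all but a proportion $O(\epsilon)$ of the $d\in\mathscr{A}$ have the following properties: $d$ has at least $(1-\frac1k)L(I_i)$ silent prime factors in each $I_i$, none of these is repeated, and $d$ has at most $(\log H)^{1/3}$ distinct prime factors in all. Each such $d$ has at least $\frac14\prod_iL(I_i)$ factorizations $d=mp_1\cdots p_k$ in which $p_i$ is a silent prime in $I_i$ that does not divide $m$.

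Take $f(d)$ to be $\max\big(0,\,2-H^\delta|\log(d/H)|\big)$ if $d\equiv a\bmod q$, and to be $0$ otherwise. Then $f\ge1$ on $\mathscr{A}$. Expanding the congruence condition in Dirichlet characters and applying Fourier inversion in $\log d$ shows that
\[
\nu(p_1,\dots,p_k)=f(mp_1\cdots p_k)
\]
is a weight for each $m$.

Cut the windows into dyadic intervals $(Y_i/2,Y_i]$. For each choice of intervals and each $m\le2^{k+1}H/\prod_iY_i$ with at most $(\log H)^{1/3}$ distinct prime factors, apply \eqref{eq:gridB} with base the character of $\QQ(\sqrt m)$. Here $s\ll(\log H)^{1/3}$, so the error terms total at most $H^{1-\eta/2}$ for large $H$. This is at most $\epsilon\cdot\#\mathscr{A}$.

For fixed $p_1,\dots,p_k$, we have $\sum_mf(mp_1\cdots p_k)\ll\#\mathscr{A}/p_1\cdots p_k$. So the main terms total $O(\epsilon\cdot\#\mathscr{A}\cdot\prod_iL(I_i))$. Dividing by the number of factorizations shows that a proportion $O(\epsilon)$ of $\mathscr{A}$ is exceptional.
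\end{proof}

\end{document}
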